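\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Loss of the outflow condition in the inviscid limit of compressible Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inviscid limit of the isentropic Navier-Stokes equations near a flat wall through which the fluid leaves at a constant subsonic speed. The limit is expected to solve the Euler equations with the same normal velocity at the wall, and this is known when the boundary layer is spectrally stable. We prove that it is false in general. We construct exact solutions, with no force and constant boundary data, which converge to a uniform subsonic flow with a different normal velocity. We deduce that a constant Euler solution need not be the inviscid limit, for data converging in $L^2$ and exponentially small forces. The defect is caused by a wave of the boundary layer which is destabilized by its own viscous sublayer.
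\end{abstract}

\section{Introduction}

We consider the isentropic Navier-Stokes equations with a small viscosity $\nu$,
\begin{equation}\label{NS1}
\partial_t \rho^\nu + \dv(\rho^\nu u^\nu) = 0,
\end{equation}
\begin{equation}\label{NS2}
\rho^\nu(\partial_t u^\nu + u^\nu\cdot\nabla u^\nu) + \nabla p(\rho^\nu) = \nu(\Delta u^\nu + \beta\nabla\dv u^\nu) + f^\nu,
\end{equation}
in $\Omega = \{(x,y)\in\TT\times\RR_+\}$, where $\TT=\RR/2\pi\mathbb Z$. The fluid is sucked through the wall at a given speed $V>0$:
\begin{equation}\label{NS3}
u^\nu = (0,-V) \quad\text{on}\quad \partial\Omega .
\end{equation}
No condition is put on the density, which is carried out of $\Omega$. Formally the limit $(\rho^0,u^0)$ satisfies the Euler equations
\begin{equation}\label{Euler1}
\partial_t \rho^0 + \dv(\rho^0 u^0) = 0, \qquad \rho^0(\partial_t u^0 + u^0\cdot\nabla u^0) + \nabla p(\rho^0) = 0 .
\end{equation}
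For a subsonic outflow these need exactly one boundary condition, and the expected one is
\begin{equation}\label{Euler2}
u_2^0 = -V \quad\text{on}\quad \partial\Omega .
\end{equation}

This condition comes from the boundary layer Ansatz
\begin{equation}\label{Ansatz}
(\rho^\nu,u^\nu)(t,x,y) \approx (\rho^0,u^0)(t,x,y) + (\rho^b,u^b)\Big(t,x,\frac y\nu\Big).
\end{equation}
Across such a layer the outgoing mass flux $j$ is constant, and the normal velocity solves
$$(1+\beta)u_2' = -j(u_2-u_2^0) + p(-j/u_2) - p(\rho^0).$$
If $(u_2^0)^2<p'(\rho^0)$, the rest point $u_2^0$ is repelling, and so $u_2$ is constant. Only the tangential velocity has a layer, which is the classical asymptotic suction profile.

There is a well developed theory of these noncharacteristic layers. For viscous perturbations of hyperbolic systems it goes back to Gisclon and Serre \cite{GS} and to Grenier and Gu\`es \cite{GG}, who treated layers of small amplitude. Smallness was replaced by a spectral condition in \cite{GR,MZ}. For compressible Navier-Stokes equations, Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} justified the inviscid limit under a uniform Evans condition on the layer, and checked this condition for small amplitudes. We refer to \cite{KK,NZ} for long time stability, and to \cite{TW,MW} for incompressible fluids.

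On the other hand, large layers may be unstable \cite{SZ}. For the suction profile this has long been known from formal and numerical computations \cite{HR,Hocking}. In several settings, an instability has been proved to invalidate the boundary layer expansion in $L^\infty$; see \cite{Grenier,DG,GN1,GN2,BG}. These results concern a vanishing neighborhood of the wall and say nothing against convergence in $L^2$. To our knowledge it has remained open whether the stability assumption of \cite{GMWZ} is needed only for \eqref{Ansatz}, or for the limit problem \eqref{Euler1}-\eqref{Euler2} itself. We show here that the limit problem can fail.

Our construction shares some features with the analysis of Grenier and Nguyen \cite{GN1}. They rescale a boundary layer into a new Navier-Stokes problem, and correct an inviscid wave of this problem by a thinner viscous sublayer. The sublayer can be controlled only below an amplitude set by the Reynolds number of the layer. For Prandtl's layer this amplitude is $\nu^{1/4}$, which is the obstruction studied in \cite{GN1}. For a suction layer, the Reynolds number is the ratio of the tangential velocity to $V$, and does not depend on $\nu$. A wave may thus stay below the threshold and yet have an effect of order one as $\nu\to0$. We show that such waves exist, and that they lower the mean density at the wall, and with it the mass flux that leaves the domain.

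\bigskip
\noindent{\bf Assumption on the fluid.} We take $p(\rho)=\rho^\gamma/\gamma$, with arbitrary fixed $\gamma>1$ and $\beta\ge0$. The sound speed at $\rho=1$ is then $1$.
\bigskip

\begin{theorem}\label{theo1}
For every small enough $M>0$, there are constants $U_\infty=O(M)$ and
$$M<V<2M,$$
and a sequence $\nu\to0$, with the following property. The problem \eqref{NS1}-\eqref{NS3} with $f^\nu=0$ has smooth travelling wave solutions such that, for all $t,x,y$,
$$
|\rho^\nu-1| + |u^\nu-(U_\infty,-M)| \le Ce^{-\eta y/\nu},
$$
where $C,\eta>0$ do not depend on $\nu$. In particular, they converge in $L^\infty(\RR_+;L^2(\Omega))$ to a subsonic solution of \eqref{Euler1} which violates \eqref{Euler2}.
\end{theorem}

\begin{theorem}\label{theo2}
Let $M,U_\infty,V$ and the sequence $\nu$ be as above. There are $\rho_+<1$ and $s>0$ such that the following holds. The constant state $(\rho_+,u_+)$, with $u_+=(U_\infty,-V)$, is a subsonic solution of \eqref{Euler1}-\eqref{Euler2}. There are smooth global solutions of \eqref{NS1}-\eqref{NS3} with
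$$
\|(\rho^\nu-\rho_+,u^\nu-u_+)_{|t=0}\|_{L^2}\le C\nu^{1/4}, \qquad \|f^\nu\|_{C^m(\RR_+\times\Omega)}\le C_me^{-\eta/\sqrt\nu}\quad\text{for all } m,
$$
which converge, in $L^2$ and uniformly in time, to the shock wave
$$
(\rho^0,u^0)=\begin{cases}\big(1,(U_\infty,-M)\big) & \text{if } y<st,\\ (\rho_+,u_+) & \text{if } y>st.\end{cases}
$$
The force $f^\nu$ is supported in $\{y\le\sqrt\nu\}$.
\end{theorem}

Theorem \ref{theo1} uses no force, but the limit of its initial data is not compatible with \eqref{Euler2}. Theorem \ref{theo2} concerns a smooth compatible Euler solution, at the cost of an exponentially small force. We do not know how to remove both restrictions at once. We make no claim on the stability of the waves, nor on impermeable walls. The proofs use no numerical computation and no spectral assumption.

\section{Construction of an unstable mode}

\subsection{A first scaling}

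We set $\kappa=M^2$, measure velocities in units of $M$, and introduce
$$
T=\frac{M^2t}{\nu},\qquad X=\frac{Mx}{\nu},\qquad Y=\frac{My}{\nu}.
$$
Until Section \ref{sec-limit} we work in these variables and denote them by $t,x,y$. The equations become \eqref{NS1}-\eqref{NS2} with viscosity $1$, no force, and pressure $p/\kappa$. For each Reynolds number $R>0$ they have the laminar solution
$$
\rho=1,\qquad u=(RU(y),-1),\qquad U(y)=1-e^{-y}.
$$
We look for solutions $\rho=1+\kappa q$, $u=(RU,-1)+v$ which depend on $(x-cRt,y)$. Let
$$
b=(R(U-c),-1),\qquad w=v+\kappa q(b+v),\qquad Q=\frac{p(1+\kappa q)-p(1)}{\kappa}-q .
$$
The mass flux in the moving frame is $b+w$, and the equations read
\begin{equation}\label{eq-v}
\begin{aligned}
b\cdot\nabla v+\nabla q-\Delta v-\beta\nabla\dv v&+RU'(v_2-\kappa q)e_1\\
&=-\sum_j\partial_j(w_jv)-\nabla Q-\kappa RU'qv_2e_1,
\end{aligned}
\end{equation}
\begin{equation}\label{eq-q}
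\dv v+\kappa\, b\cdot\nabla q=-\kappa\dv(qv).
\end{equation}
We ask that $(v,q)$ decay as $y\to\infty$, and that
\begin{equation}\label{bc}
v_1=0,\qquad v_2=\text{constant}\qquad\text{at } y=0 .
\end{equation}
The constant is an unknown. Theorem \ref{theo1} amounts to finding a solution for which it is small and negative.

\subsection{Linear modes}

Let $L^\kappa_k$ be the operator on the left of \eqref{eq-v}-\eqref{eq-q}, acting on $(v,q)(y)e^{ikx}$ with $k>0$ and $v(0)=0$. We allow complex $c$. In this section $\kappa=0$. Then $v=(\phi',-ik\phi)$, and $\omega=\phi''-k^2\phi$ solves the Orr-Sommerfeld equation with suction,
\begin{equation}\label{OS}
ikR\big[(U-c)\omega+e^{-y}\phi\big]=\omega''+\omega'-k^2\omega,\qquad \phi(0)=\phi'(0)=0 .
\end{equation}
Conversely, a solution of \eqref{OS} gives a solution of $L^0_k(v,q)=0$, with $q$ defined by the first momentum equation. At the wall this equation gives
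\begin{equation}\label{wallp}
ikq(0)=\omega'(0)+\omega(0).
\end{equation}
We use the space $H=L^2(\RR_+,e^ydy)$. Its weight is $1/|U''|$, as in the estimates of \cite{GMM} for concave profiles. If $\omega,\omega'\in H$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{trace}
|\omega(0)|\le\|\omega'\|_H .
\end{equation}

\begin{lemma}\label{lem-mode}
Let $\Im c\ge0$, and let $(v,q)\in H^1_0\times L^2$ be a nonzero solution of $L^0_k(v,q)=0$. Then
$$2k^2\le R,\qquad |c|\le1+k^{-1}+k^{-2},\qquad q(0)\ne0 .$$
In particular, the space of such solutions has dimension at most one.
\end{lemma}

\begin{proof}
The equations show that $v\neq0$ and that $v,q$ lie in every $H^m$. Normalize $\|v\|_{L^2}=1$ and test the momentum equation with $v$. The real and imaginary parts give
$$
kR\Im c+\|v'\|_{L^2}^2+k^2\le \frac R2,\qquad kR|\Re c|\le kR+\|v'\|_{L^2}+\frac R2 ,
$$
and the first two claims follow.

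Next multiply \eqref{OS} by $\chi\bar\omega$, where $\chi=e^y/(1+\epsilon e^y)$, and take the real part. Since $\chi''\le\chi'$ and $\chi e^{-y}\le1$, we find that $\int\chi(|\omega'|^2+k^2|\omega|^2)$ is bounded uniformly in $\epsilon$. Hence $\omega,\omega'\in H$, and we may take $\epsilon=0$. As $\int\phi\bar\omega$ is real, we get
$$
(kR\Im c+k^2)\|\omega\|_H^2+\|\omega'\|_H^2=-\Re\big(\omega'(0)\bar\omega(0)\big).
$$
If $q(0)=0$, the right side equals $|\omega(0)|^2$ by \eqref{wallp}. Then \eqref{trace} forces $\omega=0$, a contradiction.
\end{proof}

\subsection{Sublayer correction}

At $k=c=0$, the inviscid part of \eqref{OS} is solved by $\phi=-U$, whose vorticity is $g=e^{-y}$. This mode slips along the wall. We now correct it by a viscous sublayer and show that the correction makes it grow. This is the Tollmien-Schlichting mechanism, proved for layers without suction in \cite{GGN,GMM,YZ}. We give a direct proof for \eqref{OS}.

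\begin{proposition}\label{prop-unstable}
There are $\alpha>0$, $R^\sharp>0$ and $c$ with $\Im c>0$ such that, for $R=R^\sharp$, the equation $L^0_\alpha(v,q)=0$ has a nonzero exponentially decaying solution.
\end{proposition}

\begin{proof}
Let $G_k$ be the Dirichlet inverse of $\partial_y^2-k^2$. Its kernel
$$G_k(y,y')=\frac{e^{-k(y+y')}-e^{-k|y-y'|}}{2k}$$
is bounded by $\min(y,y')$ and tends to $G_0=-\min(y,y')$ as $k\to0$. Thus $B_k=U+e^{-y}G_k$ is bounded and selfadjoint on $H$, and $B_k\to B_0$ in operator norm. Let $N_k=-\partial_y^2-\partial_y+k^2$, with the boundary condition $\omega'(0)+\omega(0)=0$. It is selfadjoint on $H$, and nonnegative by \eqref{trace}.

For $A>0$, $\Im\zeta>0$ and small $\delta>0$, set
$$
k=A\delta,\qquad c=\zeta\delta,\qquad kR=\delta^{-3},\qquad \mathcal L=B_k-c-i\delta^3N_k .
$$
The differential equation in \eqref{OS}, with $\phi=G_k\omega$, reads $\mathcal L\omega=0$. Taking the imaginary part of $\langle\mathcal L\omega,\omega\rangle_H$, and arguing likewise for the adjoint, we see that $\mathcal L$ is invertible on the domain of $N_k$, with
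\begin{equation}\label{res}
\|\delta\mathcal L^{-1}\|_{H\to H}\le 1/\Im\zeta .
\end{equation}
In the first two steps $A$ is fixed, and limits as $\delta\to0$ are taken in $H$, locally uniformly in $\zeta$.

\medskip\noindent{\it The inviscid mode.} We claim that
\begin{equation}\label{outer}
\delta\mathcal L^{-1}g\to\frac{g}{A-\zeta}.
\end{equation}
If $B_0\omega=0$, then $\phi=G_0\omega$ satisfies $(U\phi'-U'\phi)'=0$ and $\phi(0)=0$. So $\phi$ is a multiple of $U$, and $\ker B_0=\CC g$. Hence $B_0(C_c^\infty)$ is dense in $g^\perp$. For $h\in C_c^\infty(0,\infty)$ we have $\mathcal Lh\to B_0h$, and therefore $\delta\mathcal L^{-1}B_0h\to0$. By \eqref{res}, it follows that $\delta\mathcal L^{-1}f\to0$ for every $f\in g^\perp$.

Now $g$ is in the domain of $N_k$, with $N_kg=k^2g$. From $G_kg=(e^{-y}-e^{-ky})/(1-k^2)$ we get $B_kg=kyg+O(k^2)$. Thus
$$
\delta^{-1}\mathcal Lg\to(A-\zeta)g+A(y-1)g .
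$$
Since $(y-1)g\in g^\perp$, applying $\delta\mathcal L^{-1}$ proves \eqref{outer}.

\medskip\noindent{\it The sublayer.} Let $W(Y)=\mathrm{Ai}(e^{i\pi/6}(Y-\zeta))$, which solves $(Y-\zeta)W+iW''=0$. Set
$$
\omega_S(y)=\delta^{-1}W(y/\delta),\qquad m_0=\int_0^\infty W\,dY,\qquad m_1=\int_0^\infty YW\,dY .
$$
Applying the differential expression $\mathcal L$ to $\omega_S$ gives the error
$$
E=(U-y)\omega_S+i\delta^3(\omega_S'-k^2\omega_S)+e^{-y}G_k\omega_S .
$$
The first two terms are $O(\delta^{3/2})$ in $H$. The function $\delta^{-1}G_k\omega_S$ is bounded and tends to $-m_1$ for every $y>0$. Hence $\delta^{-1}E\to-m_1g$.

The function $\omega=\omega_S-\mathcal L^{-1}E$ solves the differential equation exactly. By \eqref{res} and \eqref{outer}, $\omega-\omega_S\to m_1g/(A-\zeta)$. In particular $\omega\ne0$, since $\|\omega_S\|_H\to\infty$. The stream function $\phi=G_k\omega$ vanishes at the wall, and
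\begin{equation}\label{disp}
-\phi'(0)=\int_0^\infty e^{-ky}\omega\,dy\to m_0+\frac{m_1}{A-\zeta}.
\end{equation}
Both sides are holomorphic in $\zeta$.

\medskip\noindent{\it The dispersion relation.} Take $\zeta=A+A^{-1/2}\xi$ with $|\xi-e^{i\pi/4}|\le1/2$, so that $\Im\zeta>0$, and let $A\to\infty$. The argument of $e^{i\pi/6}(Y-\zeta)$ lies in $(-5\pi/6,\pi/6)$. In this sector we use the classical expansion $\mathrm{Ai}(s)\sim(2\sqrt\pi)^{-1}s^{-1/4}\exp(-\frac23s^{3/2})$. The $Y$-derivative of $\frac23s^{3/2}$ is $\sqrt{i(Y-\zeta)}$, whose real part is at least $|Y-\zeta|^{1/2}/\sqrt2$. Therefore, for some $\eta>0$,
$$
\Big|\frac{W(A^{-1/2}\sigma)}{W(0)}\Big|\le Ce^{-\eta\sigma},\qquad \frac{W(A^{-1/2}\sigma)}{W(0)}\to\exp(-e^{-i\pi/4}\sigma)\qquad(\sigma\ge0).
$$
By dominated convergence, $m_0\neq0$ for large $A$, and $A^{1/2}m_1/m_0\to e^{i\pi/4}$ uniformly in $\xi$. Hence
$$A^{1/2}\Big(\zeta-A-\frac{m_1}{m_0}\Big)\to\xi-e^{i\pi/4}.$$
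By Rouch\'e's theorem, for a large fixed $A$ the limit in \eqref{disp} has an isolated zero with $\Im\zeta>0$. For small $\delta$, the function $\phi'(0)$ vanishes at a nearby $\zeta$. This gives a solution of \eqref{OS}, which decays exponentially because $\omega,\omega'\in H$ and $k>0$.
\end{proof}

\section{Construction of a travelling wave}

We fix $\alpha$ and $R^\sharp$ as in Proposition \ref{prop-unstable}, and work with functions of period $2\pi/\alpha$ in $x$. Let $C_0=1+\alpha^{-1}+\alpha^{-2}$ and
$$
\cP=\{(c,R):\ |c|\le C_0+1,\ \Im c\ge0,\ 0<R\le R^\sharp+1\}.
$$

\subsection{Linear estimates}

The term $\dv(qv)$ in \eqref{eq-q} contains a full derivative of $q$. To recover it, we let the radius of analyticity in $x$ grow with $y$. This is the device of Cauchy-Kovalevskaya arguments such as \cite{SC}, with $-y$ in the role of time. For small $\theta>0$ and $k\in\alpha\mathbb Z$, we set
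$$
\|f\|_{0}=\|e^{\theta(1+|k|)y}f\|_{L^2},\qquad \|f\|_{1}=\|f'\|_0+(1+|k|)\|f\|_0,
$$
$$
\|f\|_{-1}=\inf\{\|F_1\|_0+\|F_2\|_0:\ f=(1+|k|)F_1+F_2'\}.
$$
For $k>0$, we regard $L_k^\kappa$ as a map from the space $X_k$ of pairs $(v,q)$ with $v(0)=0$ to the space $Y_k$ of pairs $(f,f_0)$, with norms
$$
\|(v,q)\|_{X_k}=\|v\|_1+\|q\|_0+\kappa\|q\|_1,\qquad \|(f,f_0)\|_{Y_k}=\|f\|_{-1}+\|f_0\|_0 .
$$
When $\kappa=0$ we only require $\|q\|_0<\infty$. Let $P^\kappa_k$ be $L^\kappa_k$ without the term $RU'(v_2-\kappa q)e_1$.

\begin{lemma}\label{lem-P}
If $\theta$ is small enough, $P_k^\kappa:X_k\to Y_k$ is invertible. Its inverse is bounded uniformly in $k\ge\alpha$, $\kappa\ge0$ and $(c,R)\in\cP$.
\end{lemma}

\begin{proof}
Multiply the unknowns and the sources by $e^{\tau y}$, where $\tau=\theta(1+k)$. This removes the weight from the norms, and replaces $\partial_y$ by $\partial_y-\tau$. Let $S=ikR(U-c)-\partial_y$. We first keep the shift only in the term containing $\kappa$, and consider
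\begin{equation}\label{model}
Sv+\nabla q-\Delta v-\beta\nabla\dv v=f,\qquad \dv v+\kappa(S+\tau)q=f_0 .
\end{equation}
Since $\Im c\ge0$ and $-\Re\int q'\bar q=\frac12|q(0)|^2$, we have
\begin{equation}\label{accretive}
\Re\langle Sv,v\rangle\ge0,\qquad \Re\langle(S+\tau)q,q\rangle\ge\tau\|q\|_0^2 .
\end{equation}
Testing \eqref{model} with $(v,q)$ thus gives
$$\|v\|_1^2\le C\big(\|f\|_{-1}\|v\|_1+\|f_0\|_0\|q\|_0\big).$$
There is a field $\varphi$ with $\varphi(0)=0$, $\dv\varphi=q$ and $\|\varphi\|_1\le C\|q\|_0$. Indeed, by scaling we may take $k=1$, solve $\psi''-\psi=q$ with $\psi'(0)=0$, and add to $\nabla\psi$ a multiple of $\nabla^\perp(ye^{-y})$. Testing with $\varphi$ gives $\|q\|_0\le C(\|v\|_1+\|f\|_{-1})$. Hence
\begin{equation}\label{est1}
\|v\|_1+\|q\|_0\le C(\|f\|_{-1}+\|f_0\|_0),
\end{equation}
with $C$ independent of $\theta$. The shifts we left out change the sources by at most $C\theta(\|v\|_1+\|q\|_0)$. So \eqref{est1} holds for the full system when $\theta$ is small.

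The second equation now bounds $\kappa\|(S+\tau)q\|_0$. By \eqref{accretive} this bounds $\kappa\tau\|q\|_0$, and then $\kappa\|q'\|_0$. This proves the uniform estimate.

The operator $S+\tau:H^1\to L^2$ is invertible, by integration from $y=\infty$. For fixed $k$ and large $\kappa$, eliminating $q$ leaves an $O(\kappa^{-1})$ perturbation of a coercive equation for $v$, which is solvable. The method of continuity gives solvability for all $\kappa>0$, and a weak limit gives it for $\kappa=0$.
\end{proof}

We fix such a $\theta<1/2$, small enough that the mode of Proposition \ref{prop-unstable} lies in $X_\alpha$. The operator $L_k^\kappa-P_k^\kappa$ is compact, and its norm is $O(k^{-2})$. Therefore $L_k^\kappa$ is Fredholm of index $0$, and it is uniformly invertible for large $k$.

\subsection{Loss of stability}

We say that $c$ is an eigenvalue of the harmonic $n\ge1$ if $L^0_{n\alpha}$ is not invertible. By Lemma \ref{lem-mode}, eigenvalues in $\cP$ satisfy $|c|\le C_0$, occur for finitely many $n$, and have a one dimensional kernel. For fixed $R$ they are isolated, by the analytic Fredholm theorem.

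Near such an eigenvalue the problem reduces to a scalar equation. Choose $h_n\in C_c^\infty((0,\infty);\CC^2)$ such that $(h_n,0)$ is not in the range of $L^0_{n\alpha}$. This is possible because the divergence is onto, by Lemma \ref{lem-P}. Choose a bounded linear form $\ell_n(v)$ which does not vanish on the kernel. The bordered operator
$$
\widetilde L_n^\kappa(v,q,s)=\big(L^\kappa_{n\alpha}(v,q)+s(h_n,0),\ \ell_n(v)\big),\qquad s\in\CC,
$$
is then invertible for $\kappa=0$ and nearby $(c,R)$. Whenever it is invertible, we set
$$
(v^{n,\kappa},q^{n,\kappa},d_n^\kappa)=(\widetilde L_n^\kappa)^{-1}(0,1).
$$
The function $d^0_n(c,R)$ is analytic, and its zeros are the nearby eigenvalues. When $\kappa=0$ we have $v_2''=-in\alpha v_1'$. The second momentum equation then shows that $q^{n,0}$ depends continuously on $(c,R)$ in the norm $\|\cdot\|_1$.

\begin{lemma}\label{lem-cross}
There are a closed rectangle $\cD\subset\cP$ of real parameters $(c,R)$, and a finite set $\cN$ of harmonics, with the following properties.
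\begin{itemize}
\item For $n\notin\cN$, the operator $L^0_{n\alpha}$ is invertible on $\cD$.
\item For $n\in\cN$, the operator $\widetilde L^0_n$ is invertible on $\cD$, and $q^{n,0}(0)\ne0$ on $\cD$.
\item The functions $d^0_n$, $n\in\cN$, do not vanish on $\partial\cD$. For one orientation of $\partial\cD$, their winding numbers are all nonnegative and not all zero.
\end{itemize}
\end{lemma}

\begin{proof}
Call $R<R^\sharp+1$ unstable if some harmonic has an eigenvalue with $\Im c>0$, and neutral if some harmonic has a real eigenvalue. The unstable values form an open set, by Rouch\'e's theorem, and this set contains $R^\sharp$. Let $R_*$ be its infimum. Then $R_*\ge2\alpha^2$, and $R_*$ is not unstable.

We claim that neutral values do not accumulate at $R_*$. Otherwise, let $R_0\le R_*$ be their smallest accumulation point. Near each of the finitely many real eigenvalues at $R_0$, the Weierstrass preparation theorem represents the eigenvalues of the corresponding harmonic as the roots $c_a(R)$ of a monic polynomial with coefficients analytic in $R$. Let $\Pi(R)$ be the product, over these polynomials, of the resultants
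$$\prod_{a,a'}\big(c_a(R)-\overline{c_{a'}(R)}\big).$$
It is real analytic near $R_0$ and vanishes at each nearby neutral value, so it vanishes identically. For $R<R_0$ all the roots have $\Im c_a\le0$, and so $\Pi(R)=0$ forces one of them to be real. Thus every $R$ slightly below $R_0$ is neutral. This contradicts the choice of $R_0$, and proves the claim.

Take unstable values $R_j\downarrow R_*$. Along a subsequence, the unstable eigenvalues belong to one harmonic and converge to a real eigenvalue $c_*$ at $R_*$. Let $\cN$ be the set of harmonics for which $c_*$ is an eigenvalue at $R_*$. Take $r$ small, then $j$ large, and let
$$
\cD=[c_*-r,c_*+r]\times[2R_*-R_j,R_j].
$$
The first two properties follow by continuity from Lemma \ref{lem-mode}.

For $n\in\cN$, the function $d_n^0$ has no zero with $|c-c_*|=r$ and $|R-R_*|\le R_j-R_*$. By the claim, it has no real zero on the top and bottom sides of $\cD$. By the argument principle, its winding number along $\partial\cD$ is the number of its zeros in the half disc $\{|c-c_*|<r,\ \Im c>0\}$ at $R=R_j$, minus that number at $R=2R_*-R_j$. The second number is zero for all $n$. The first is positive for at least one $n$.
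\end{proof}

\subsection{Small Mach number}

\begin{lemma}\label{lem-Mach}
For small $\kappa>0$, the operators $L^\kappa_{n\alpha}$, $n\notin\cN$, and $\widetilde L^\kappa_n$, $n\in\cN$, are invertible, uniformly in $n$, $\kappa$ and $(c,R)\in\cD$. For $n\in\cN$, we have on $\cD$
\begin{equation}\label{close}
\begin{gathered}
|d_n^\kappa-d_n^0|\le C\kappa,\qquad |q^{n,\kappa}(y)-q^{n,0}(0)|\le C(\kappa^{1/2}+y^{1/2}),\\
|v_2^{n,\kappa}(y)|\le C(y^{3/2}+\kappa y^{1/2}).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Only finitely many $n$ need to be considered, and the operators have index $0$. Suppose that the uniform estimate fails for some $n\in\cN$. Then there are $\kappa_j\to0$, parameters converging in $\cD$, and triples $(v_j,q_j,s_j)$ of norm one whose images tend to $0$. Any weak limit lies in the kernel of $\widetilde L_n^0$, and so it is zero. Hence $s_j\to0$, and $U'(v_{j,2}-\kappa_jq_j)\to0$ in the norm $\|\cdot\|_0$ by compactness. Lemma \ref{lem-P} then gives $\|(v_j,q_j)\|_{X_{n\alpha}}\to0$, a contradiction. The case $n\notin\cN$ is the same, without $s_j$.

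Since $\|q^{n,0}\|_1\le C$, the triple $(v^{n,0},q^{n,0},d_n^0)$ solves the bordered problem for $\kappa>0$ up to an error $O(\kappa)$. Therefore
$$
\|v^{n,\kappa}-v^{n,0}\|_1+\|q^{n,\kappa}-q^{n,0}\|_0+\kappa\|q^{n,\kappa}-q^{n,0}\|_1+|d_n^\kappa-d_n^0|\le C\kappa .
$$
So $q^{n,\kappa}$ is bounded in $H^1$, and $\|q^{n,\kappa}-q^{n,0}\|_{L^\infty}\le C\kappa^{1/2}$. This gives the first two bounds. For the third, drop the superscripts and integrate the linear mass equation, with $k=n\alpha$:
$$
v_2(y)=-ik\int_0^y\big(v_1+\kappa R(U-c)q\big)\,dy'+\kappa\big(q(y)-q(0)\big).
$$
It remains to use $|v_1(y)|+|q(y)-q(0)|\le Cy^{1/2}$ and $\kappa y\le y^{3/2}+\kappa y^{1/2}$.
\end{proof}

In particular, for small $\kappa$ the functions $d_n^\kappa$ have the same winding numbers as the $d_n^0$.

\subsection{Nonlinear wave}

Several harmonics may be resonant, and the crossing may be degenerate. We therefore use a topological form of the Hopf bifurcation theorem, which goes back to \cite{AY,Ize,CMY}. We include a proof of the version we need.

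\begin{lemma}\label{lem-top}
Let $\Sigma$ be a sphere centered at $0$ in $\CC^{\cN}$, on which the circle acts by $z_n\mapsto e^{in\vartheta}z_n$. Let $s:\Sigma\times\cD\to\CC^{\cN}$ be continuous and equivariant. Let $d_n:\partial\cD\to\CC\setminus\{0\}$ be continuous, with winding numbers $a_n$ such that $\sum a_n/n\ne0$. If
$$|s-(d_nz_n)_n|<|(d_nz_n)_n|\qquad\text{on }\Sigma\times\partial\cD,$$
then $s$ has a zero.
\end{lemma}

\begin{proof}
Suppose not. After a linear homotopy in a collar, we may assume that $s=(d_nz_n)_n$ on $\Sigma\times\partial\cD$. Let $m=|\cN|$, and let $\Phi:S^{2m-1}\to\Sigma$ send $(\zeta_n)$ to the positive multiple of $(\zeta_n^n)$ that lies on $\Sigma$. Both $\Phi$ and $s\circ\Phi$ define sections of $\bigoplus_n\mathcal O(n)$ over $\CC P^{m-1}$.

Glue a second disc to $\cD$ to obtain $S^2$. Let $E_n$ be the line bundle on $S^2$ with clutching function $d_n$. Then $s\circ\Phi$ over $\cD$ and $\Phi$ over the second disc form a nowhere vanishing section of $\bigoplus_n\mathcal O(n)\otimes E_n$ over $\CC P^{m-1}\times S^2$. But if $h$ and $\sigma$ are suitable generators of the cohomology of the two factors, so that $h^m=\sigma^2=0$, the Euler class of this bundle is
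$$
\prod_n(nh+a_n\sigma)=\Big(\prod_nn\Big)\Big(\sum_n\frac{a_n}n\Big)h^{m-1}\sigma\ne0 .
$$
This is a contradiction.
\end{proof}

Let $\cA$ be the space of real functions $f=\sum_{n\in\mathbb Z}f_n(y)e^{in\alpha x}$ with
$$
\|f\|_\cA=\sum_ne^{|n|}\|f_n\|_1<\infty,
$$
where the norm of $f_n$ is taken with $k=n\alpha$. The weights are submultiplicative and $H^1(\RR_+)\subset L^\infty$, so $\cA$ is a Banach algebra.

\begin{proposition}\label{prop-wave}
Fix a small $\kappa>0$. For every small $r>0$, there are $(c,R)\in\cD$, a vector $z\in\CC^\cN$ with $|z|=r$, and a smooth solution of \eqref{eq-v}-\eqref{bc} such that
\begin{equation}\label{wave}
(v,q)=2\Re\sum_{n\in\cN}z_n(v^{n,\kappa},q^{n,\kappa})e^{in\alpha x}+O(r^2)\qquad\text{in }\cA^3 .
\end{equation}
This solution and all its derivatives are $O(e^{-\theta y})$.
\end{proposition}

\begin{proof}
Constants may now depend on $\kappa$. The norm of $X_k$ is then equivalent to $\|v\|_1+\|q\|_1$, uniformly in $k$. Let $\langle\cdot\rangle$ denote the mean in $x$. Equation \eqref{eq-q} says that $\dv w=0$, so its mean amounts to $\langle w_2\rangle=0$. The terms of \eqref{eq-v} containing $U'$ add up to $RU'w_2e_1$, and thus have zero mean. Integrating from infinity, we find that the mean of the system is equivalent to
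\begin{equation}\label{mean1}
\langle q\rangle=\kappa^{-1}\langle v_2\rangle+\langle qv_2\rangle,\qquad \langle v_1\rangle'+\langle v_1\rangle=\langle w_2v_1\rangle,
\end{equation}
\begin{equation}\label{mean2}
(\kappa^{-1}-1)\langle v_2\rangle-(1+\beta)\langle v_2\rangle'=-\langle qv_2+w_2v_2+Q\rangle .
\end{equation}
We solve for $\langle v_1\rangle$ with $\langle v_1\rangle(0)=0$, and for $\langle v_2\rangle$ by integrating from infinity. Both solution operators are bounded from $\|\cdot\|_0$ to $\|\cdot\|_1$.

Let $F_n$ be the $n$-th Fourier coefficient of the right side of \eqref{eq-v}-\eqref{eq-q}. For $n\ge1$, we solve
$$
L^\kappa_{n\alpha}(v,q)_n=F_n\quad(n\notin\cN),\qquad \widetilde L_n^\kappa((v,q)_n,s_n)=(F_n,z_n)\quad(n\in\cN),
$$
and we define the negative modes by conjugation. The expressions $w_jv$, $qv$ and $Q$ are analytic functions of $(v,q)\in\cA^3$, with components in $\cA$, and vanish to second order at $0$. By Lemma \ref{lem-Mach} and the contraction principle, for small $z$ the whole system has a unique small solution. It is continuous in $(z,c,R)$, satisfies \eqref{wave} with $r=|z|$, and
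$$
s_n=d_n^\kappa(c,R)z_n+O(|z|^2),
$$
uniformly on $\cD$. By uniqueness and invariance under translations in $x$, the map $s=(s_n)_{n\in\cN}$ is equivariant. Lemmas \ref{lem-cross}, \ref{lem-Mach} and \ref{lem-top} give a zero of $s$ with $|z|=r$, that is, a solution of \eqref{eq-v}-\eqref{bc}.

All $x$-derivatives of $(v,q)$ are in $H^1_y$ with the weight $e^{\theta y}$. Suppose that they are in $H^m_y$. Equation \eqref{eq-v} expresses $\partial_y^2v$ through terms in $H^{m-1}_y$, so $v\in H_y^{m+1}$. Also $w_2\in H_y^{m+1}$, because $\partial_yw_2=-\partial_xw_1$. Since $w_2=v_2+\kappa q(v_2-1)$ and $v_2$ is small, $q\in H_y^{m+1}$. The same holds for their $x$-derivatives, and induction ends the proof.
\end{proof}

\section{Large scale behavior}

\subsection{Link between the wave and the outflow velocity}

\begin{proposition}\label{prop-defect}
If $\kappa$ is small, and then $r$ is small, the wave of Proposition \ref{prop-wave} satisfies $-1<v_2<0$ at $y=0$.
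\end{proposition}

\begin{proof}
Let $\Lambda=(1-\kappa)/((1+\beta)\kappa)$. By \eqref{mean2},
$$
-\langle v_2\rangle(0)=\frac1{1+\beta}\int_0^\infty e^{-\Lambda y}\langle qv_2+w_2v_2+Q\rangle\,dy .
$$
Up to cubic terms, $w_2v_2=v_2^2-\kappa qv_2$ and $Q=\frac{\gamma-1}2\kappa q^2$. Inserting \eqref{wave}, we obtain
$$
-\langle v_2\rangle(0)=\sum_{n\in\cN}J_n|z_n|^2+O(r^3),
$$
where
$$
J_n=\frac1{1+\beta}\int_0^\infty e^{-\Lambda y}\Big[(\gamma-1)\kappa|q^{n,\kappa}|^2+2(1-\kappa)\Re\big(q^{n,\kappa}\,\overline{v_2^{n,\kappa}}\big)+2|v_2^{n,\kappa}|^2\Big]dy .
$$
Since $\Lambda$ is of order $\kappa^{-1}$, the bounds \eqref{close} give
$$
J_n=(\gamma-1)\kappa^2|q^{n,0}(0)|^2+O(\kappa^{5/2}),
$$
uniformly on $\cD$. By Lemma \ref{lem-cross}, the wall pressure $|q^{n,0}(0)|$ has a positive lower bound on $\cD$. Since $\gamma>1$, each $J_n$ has a positive lower bound once $\kappa$ is small and fixed. We conclude by taking $r$ small.
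\end{proof}

\subsection{Inviscid limit}\label{sec-limit}

\begin{proof}[Proof of Theorem \ref{theo1}]
We return to the original variables, with $\kappa=M^2$. Take the wave of Proposition \ref{prop-defect}, and set
$$
\rho^\nu=1+M^2q(X-cRT,Y),\qquad u^\nu=M\big[(RU(Y),-1)+v(X-cRT,Y)\big].
$$
These functions are $2\pi$-periodic in $x$ whenever $M\alpha/\nu$ is an integer, which defines the sequence of viscosities. They solve \eqref{NS1}-\eqref{NS3} with $f^\nu=0$ and
$$
V=M\big(1-\langle v_2\rangle(0)\big)\in(M,2M),
$$
and $V$ does not depend on $\nu$. The stated bound holds with $U_\infty=MR\le M(R^\sharp+1)$ and $\eta=\theta M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo2}]
We connect the two constant states by a classical viscous shock \cite{Gilbarg}. Define $\rho_+\in(0,1)$, the mass flux $j$ and the speed $s$ by the Rankine-Hugoniot relations
$$
(V-M)^2=\big(p(1)-p(\rho_+)\big)\big(\rho_+^{-1}-1\big),\qquad j=\frac{V-M}{\rho_+^{-1}-1},\qquad s=j-M .
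$$
For small $M$, both $\rho_+$ and $j$ are close to $1$. So $s>0$, and $(\rho_+,u_+)$ is subsonic. Consider the equation
$$
(1+\beta)j\tau'=p(1)-p(1/\tau)-j^2(\tau-1).
$$
Its right side is strictly concave and vanishes at $1$ and $\rho_+^{-1}$. It therefore has a solution which increases from $1$ to $\rho_+^{-1}$ and converges exponentially at both ends. Then
$$
\rho=1/\tau,\qquad u=(U_\infty,\ s-j\tau),\qquad \tau=\tau\Big(\frac{y-\sqrt\nu-st}{\nu}\Big),
$$
solves \eqref{NS1}-\eqref{NS2} on $\TT\times\RR$ with no force.

We glue this shock to the wave of Theorem \ref{theo1}, keeping the mass equation exact. Each of the two solutions can be written as
\begin{equation}\label{pot}
\rho=1+\partial_y\Xi,\qquad \rho u_1=U_\infty+\partial_y\Theta,\qquad \rho u_2=-M-\partial_t\Xi-\partial_x\Theta .
\end{equation}
Here $\Xi$ and $\Theta$ are the primitives which vanish at $y=+\infty$ for the wave, and at $y=-\infty$ for the shock. In the strip $\sqrt\nu/3\le y\le2\sqrt\nu/3$, both pairs of potentials are $O(e^{-\eta/\sqrt\nu})$ with all their derivatives, uniformly in $t\ge0$, for some $\eta>0$.

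Using a smooth cutoff in $y/\sqrt\nu$, we pass across this strip from the potentials of the wave to those of the shock. We define $(\rho^\nu,u^\nu)$ by \eqref{pot}. Then $\rho^\nu>0$, and \eqref{NS1} and \eqref{NS3} hold exactly. The residual $f^\nu$ in \eqref{NS2} is supported in the strip, and satisfies the stated bounds after decreasing $\eta$.

Finally, $(\rho^\nu,u^\nu)$ is bounded. It is exponentially close to $(\rho^0,u^0)$ outside neighborhoods of width $O(\sqrt\nu)$ of the lines $y=0$ and $y=st$. Hence
$$
\sup_{t\ge0}\|(\rho^\nu-\rho^0,u^\nu-u^0)(t)\|_{L^2}\le C\nu^{1/4}.
$$
At $t=0$ we have $(\rho^0,u^0)=(\rho_+,u_+)$, which completes the proof.
\end{proof}

\end{document}
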